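\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Scaling limits of cross-ratio dynamics\\ and domino tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A map of the square lattice to the plane is discrete conformal if it takes every cell to a quadrilateral with cross-ratio $-1$; the rows of such a map form an orbit of the cross-ratio dynamics on polygons. We find the scaling limits of embedded discrete conformal maps. In general they are not conformal. The alternating sums of the directions of the edges define a height function, and its boundary values select a limit shape of random domino tilings. In the liquid region of this limit shape the maps converge, along subsequences, to a quasiconformal map whose Beltrami coefficient is an explicit function of the slope. No bound on the shapes of the quadrilaterals is assumed, and every such quasiconformal map occurs as a limit. If the images are convex, the tilings in question are those of the lattice domains themselves. We also prove an analog of the Rodin--Sullivan rigidity theorem: an embedding of the whole lattice with angles bounded away from $0$ and $\pi$ is a tiling by half-turns of one quadrilateral.
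\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation: polygons with many sides}

Arnold, Fuchs, Izmestiev and Tabachnikov \cite{AFIT} call two $n$-gons in $\mathbb{CP}^1$ $\alpha$-related if $[p_i,p_{i+1},q_i,q_{i+1}]=\alpha$ for all $i$, and they prove that this relation is completely integrable for each $n$. They point out that, for one value of $\alpha$, an orbit is a periodic \emph{discrete conformal map} in the sense of Bobenko and Pinkall \cite{BP}. This is a map $f$ of the square lattice such that the images of the consecutive vertices of every cell satisfy
\begin{equation}\label{cr}
\frac{(f_1-f_2)(f_3-f_4)}{(f_2-f_3)(f_4-f_1)}=-1 .
\end{equation}
With the order of the arguments used in \cite{AFIT}, this is the case $\alpha=1/2$. We ask what happens when the number of sides and the number of iterations both grow.

The name suggests an answer. Every cell goes to a M\"obius image of a square, so fine meshes should approximate conformal maps. For circle packings the corresponding statement is the theorem of Rodin and Sullivan \cite{RS}, and it rests on the rigidity of the hexagonal packing.

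For equation \eqref{cr}, both convergence and rigidity fail in this form. Take a convex quadrilateral satisfying \eqref{cr} and tile the plane with its copies, using half-turns about the midpoints of the sides. This \emph{half-turn tiling} is an embedded discrete conformal map. Seen from afar, it is an affine map, and it is not conformal unless the quadrilateral is a square.

So one wants to know which maps are limits of discrete conformal maps, what selects the limit, and whether the half-turn tilings are the only obstruction to rigidity. The answers come from the theory of random domino tilings.

\subsection{Plan of the paper and main results}

In Section \ref{sec:maps} we attach to a discrete conformal immersion a \emph{height function} $h$. Its increment along a lattice path is the alternating sum of the angles through which the edges are rotated, an imaginary counterpart of the alternating perimeter of \cite{AFIT}. The height function minimizes a convex functional whose density is minus the entropy of domino tilings.

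Section \ref{sec:reg} contains the estimates. The main one (Theorem \ref{flat}) says that if $h$ is close to an affine function on a large square, then every single cell near its center has nearly the corresponding shape.

The main result of the paper is in Section \ref{sec:limits} (Main Theorem \ref{main1}). Suppose that the boundary heights of a sequence of embeddings converge, after rescaling, to the boundary values of a domino limit shape $H$. Then, on each component of the liquid region of $H$, the normalized maps have a subsequence that converges, together with its first differences, to an embedding $f$ with
\begin{equation}\label{belt}
\frac{f_{\bar z}}{f_z}=\left(\frac{\tan H_y-i\tan H_x}{1+\sqrt{1+\tan^2H_x+\tan^2H_y}}\right)^{2}.
\end{equation}
Here the coordinate axes run along the diagonals of the cells. Thus the limit is conformal exactly when $H$ is constant on that component. In the frozen region the quadrilaterals degenerate. Nothing is assumed about the shapes of the quadrilaterals.

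For maps onto convex polygons, the boundary heights are determined by the lattice domains: they are the boundary heights of the domino tilings of these same domains (Corollary \ref{convex}). For example, embeddings of lattice rectangles onto convex polygons have only conformal limits.

In Section \ref{sec:converse} we show that every solution of \eqref{belt} that is a diffeomorphism is a limit of discrete conformal embeddings (Main Theorem \ref{main2}). Section \ref{sec:entire} concerns maps of the whole lattice. An embedding with angles bounded away from $0$ and $\pi$ is a half-turn tiling (Main Theorem \ref{main3}).

The limit theorems are interior statements. We do not determine the boundary behavior of the limit, and we do not claim that a given lattice domain can be mapped onto a given region. We also do not know whether the bound on the angles can be dropped from the rigidity theorem.

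\subsection{Related work}

Periodic discrete conformal maps were integrated in \cite{HMNP}. Affolter, George and Ramassamy \cite{AGR} identified the cross-ratio dynamics on $n$-gons with a dimer integrable system on a torus. That connection concerns the integrals for fixed $n$, and it is different from the one found here.

Convergence to conformal maps is known for special solutions of \eqref{cr}. Schramm \cite{Sch} proved rigidity and convergence for orthogonal circle patterns; these are the solutions whose height function is constant on one of the two parity classes of vertices. Matthes \cite{Mat} treated Cauchy problems with analytic data. For circle packings and for vertex scalings of triangulations, see \cite{RS,HS,LSW}. The rigidity proofs for these models rely on maximum principles or on fixed point indices. The difference of two solutions of \eqref{cr} satisfies an equation with complex coefficients, and we use energy estimates instead. To our knowledge, the limits of general solutions have not been determined before.

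Several ingredients are known. The substitution of Lemma \ref{potential} is the passage to the Hirota equation, see \cite{BS}. The variational principle of Section \ref{sec:weak} is a dual form of the one given by Bobenko, Sechelmann and Springborn \cite{BSS} for meshes of inscribed polygons. For triangles, a relation between such functionals and dimers is noted in \cite{BPS}; see also \cite{KLRR}. The entropy of domino tilings was computed, in terms of an inscribed quadrilateral, by Cohn, Kenyon and Propp \cite{CKP}, and the complex Burgers equation for limit shapes is due to Kenyon and Okounkov \cite{KO}. Section \ref{sec:reg} adapts to the lattice Widman's hole filling \cite{Wid} and the blow-up method of partial regularity theory \cite{Ev,AG}.

\section{Maps, heights, and entropy}\label{sec:maps}

\subsection{The lattice}

We turn the square lattice by $45^\circ$ and write it as
$$
\Gamma=\Z[i]\cup\Big(\Z[i]+\frac{1+i}{2}\Big).
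$$
The vertices in $\Z[i]$ are \emph{even}, the others are \emph{odd}, and we put $\chi(z)=1$ and $\chi(z)=-1$, respectively. Every edge joins an even vertex to an odd one. The face $Q$ with center $z_0$ has the vertices
$$
z_1=z_0-\tfrac12,\quad z_2=z_0-\tfrac i2,\quad z_3=z_0+\tfrac12,\quad z_4=z_0+\tfrac i2 .
$$
There are two \emph{types} of faces, according to the parity of $z_1$. For a function $\phi$ on the vertices, set
$$
D_1\phi=\phi(z_3)-\phi(z_1),\quad D_2\phi=\phi(z_4)-\phi(z_2),\quad D\phi=(D_1\phi,D_2\phi),
$$
and let $|\phi|_Q$ be the maximum of $|\phi|$ over the vertices of $Q$. Each parity class is a copy of $\Z^2$ whose edges are diagonals of faces.

A \emph{lattice domain} is a union of faces homeomorphic to a closed disk. If $\psi$ vanishes at its boundary vertices, then for every $\phi$ one has
\begin{equation}\label{stokes}
\sum_Q\,(D_2\phi\, D_1\psi-D_1\phi\, D_2\psi)=0 .
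\end{equation}
Indeed, the coefficient of $\psi(z)$ is, up to sign, the sum of the increments of $\phi$ around the square formed by the four neighbors of $z$.

\begin{definition}
A solution $f$ of \eqref{cr} is an \emph{immersion} if all the quadrilaterals $f_1f_2f_3f_4$, where $f_j=f(z_j)$, are strictly convex and positively oriented, and the four angles at every interior vertex add up to $2\pi$. We cut the faces along their horizontal diagonals and extend $f$ linearly to the triangles. The immersion is an \emph{embedding} if this extension is injective.
\end{definition}

\subsection{The potential and the height function}

For an immersion $f$ and an edge $zz'$, put
$$
\lambda(zz')=\log\frac{f(z')-f(z)}{z'-z}.
$$
We choose the branches so that $\Im\lambda$ differs by less than $\pi/2$ on adjacent sides of a face. This is possible because the angle sums of all faces and at all interior vertices are $2\pi$.

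By \eqref{cr}, the alternating sum of $\lambda$ over the sides of a face lies in $2\pi i\Z$. Its imaginary part is less than $\pi$ in absolute value, so it vanishes. Hence there is a function $U=u+ih$ on the vertices such that
$$
U(z)-U(z')=\lambda(zz')\qquad (z\ \text{even},\ z'\ \text{odd}).
$$
We call $U$ the \emph{potential} and $h$ the \emph{height function} of $f$. Composing $f$ with a similarity changes $U$ by a constant on each parity class.

The map $A\mapsto\zeta=\tanh(A/2)$ takes the strip $S=\{|\Im A|<\pi/2\}$ onto the unit disk. Define $g\colon S\to S$ by
$$
\tanh\frac{g(A)}2=-i\tanh\frac A2 .
$$
The function $g$ is odd, and $g'(A)=-i/\cosh A$. Since $\Re\cosh A>0$ on $S$, we have $\Im g'<0$.

\begin{lemma}\label{potential}
A function $U$ on a lattice domain is the potential of an immersion if and only if, on every face,
\begin{equation}\label{eq}
D_1U\in S,\qquad D_2U=g(D_1U).
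\end{equation}
In this case, put $A=D_1U$, $B=D_2U$, and let $V$ be the mean of $\lambda$ over the sides of the face. The angles of the image of the face are $\pi/2\pm\Im A$ and $\pi/2\pm\Im B$, and
\begin{equation}\label{diag}
D_1f=e^V\sqrt{\cosh A},\qquad D_2f=\frac{i\,e^V}{\sqrt{\cosh A}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_1$ be even. Then
\begin{equation}\label{lam}
\begin{aligned}
\lambda_{12}&=V-\tfrac12(A-B),&\qquad \lambda_{23}&=V+\tfrac12(A+B),\\
\lambda_{34}&=V+\tfrac12(A-B),& \lambda_{41}&=V-\tfrac12(A+B).
\end{aligned}
\end{equation}
If $z_1$ is odd, the same formulas hold with $-A,-B$ in place of $A,B$. Nothing in the statement is affected by this change.

The consecutive sides of the image are $\frac{1-i}{2}$ times $e^{\lambda_{12}}$, $ie^{\lambda_{23}}$, $-e^{\lambda_{34}}$, $-ie^{\lambda_{41}}$. They add up to zero if and only if
$$
\sinh\frac{B-A}2+i\sinh\frac{A+B}2=0,\quad\text{that is,}\quad \tanh\frac B2=-i\tanh \frac A2 .
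$$
The angles at $f_1,f_2,f_3,f_4$ are $\frac\pi2-\Im B$, $\frac\pi2-\Im A$, $\frac\pi2+\Im B$, $\frac\pi2+\Im A$. So a potential satisfies \eqref{eq}.

Conversely, if \eqref{eq} holds, these sides close up to convex, positively oriented quadrilaterals satisfying \eqref{cr}. The deviations of the four angles at a vertex from $\pi/2$ telescope to zero, so we get an immersion.

Finally,
$$
D_1f=e^{V+B/2}\Big(\cosh\frac A2+i\sinh\frac A2\Big)=e^V\,\frac{\cosh(A/2)}{\cosh(B/2)} ,
$$
and the square of the last fraction is $(1+\zeta^2)/(1-\zeta^2)=\cosh A$. The other diagonal is computed in the same way.
\end{proof}

\subsection{The entropy}

Let $\Pi=(-\pi/2,\pi/2)^2$. For $A\in S$, put $B=g(A)$ and $p=(\Im A,\Im B)$. From $e^A=(1+\zeta)/(1-\zeta)$ and $e^B=(1-i\zeta)/(1+i\zeta)$ we get $2\zeta/(1-|\zeta|^2)=-\tan p_2+i\tan p_1$, that is,
\begin{equation}\label{zeta}
\zeta=\frac{-\tan p_2+i\tan p_1}{1+\sqrt{1+\tan^2p_1+\tan^2p_2}} .
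\end{equation}
Hence $A\mapsto p$ is a diffeomorphism from $S$ to $\Pi$. In other words, the slope $Dh$ determines the shape of a face of a given type.

The quadrilateral \eqref{lam} is inscribed in a circle. Let $\beta_{12},\beta_{23},\beta_{34},\beta_{41}$ be the inscribed angles subtended by its sides. Their sum is $\pi$, and
\begin{equation}\label{betas}
\begin{gathered}
\beta_{12}-\beta_{34}=p_1+p_2,\qquad \beta_{23}-\beta_{41}=p_1-p_2,\\
\sin\beta_{12}\sin\beta_{34}=\sin\beta_{23}\sin\beta_{41}.
\end{gathered}
\end{equation}
Define
$$
\sigma(p)=-\sum\Lambda(\beta_{jk}),\qquad \Lambda(t)=-\int_0^t\log|2\sin s|\,ds .
$$
Relations \eqref{betas} are the ones that define the entropy of domino tilings in \cite{CKP}. In the notation of that paper,
$$
\sigma(p)=-\pi\,\mathrm{ent}\big(\tfrac2\pi(p_1+p_2),\tfrac2\pi(p_1-p_2)\big).
$$

\begin{lemma}\label{sigma}
One has $\nabla\sigma(p)=(\Re B,-\Re A)$. The Hessian of $\sigma$ is positive definite on $\Pi$, and $\sigma$ extends continuously by zero to $\partial\Pi$. In particular, $\sigma<0$ on $\Pi$.
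\end{lemma}

\begin{proof}
The sides are proportional to $\sin\beta_{jk}$, and $\sum d\beta_{jk}=0$. Hence $d\sigma=\sum\Re\lambda_{jk}\,d\beta_{jk}$, which equals $\Re B\,dp_1-\Re A\,dp_2$ by \eqref{lam} and \eqref{betas}. The Hessian form is
$$
d\Re B\;d\Im A-d\Re A\;d\Im B=-\Im g'(A)\,|dA|^2>0 .
$$
When $p$ approaches $\partial\Pi$, two of the angles $\beta_{jk}$ tend to zero, and the sum of the other two tends to $\pi$. It remains to use $\Lambda(t)+\Lambda(\pi-t)=0$.
\end{proof}

We put $\sigma=+\infty$ outside $\overline\Pi$ and denote the subdifferential of $\sigma$ by $\partial\sigma$. Let $\Pi_c=[-\frac\pi2+c,\frac\pi2-c]^2$. The next lemma replaces uniform ellipticity, which fails near $\partial\Pi$.

\begin{lemma}\label{convexity}
Let $q\in\Pi_c$, $p\in\overline\Pi$ and $\xi\in\partial\sigma(p)$. Put
$$
e=(\xi-\nabla\sigma(q))\cdot(p-q),\qquad X=|p-q|+|\xi-\nabla\sigma(q)| .
$$
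The following hold with a constant $C$ that depends only on $c$.
\begin{enumerate}
\item $C^{-1}\min(X,X^2)\le e\le C\min(X,X^2)$. In particular, $|p-q|^2\le Ce$ and $X\le C(\sqrt e+e)$.
\item $|\xi-\nabla\sigma(q)-\nabla^2\sigma(q)(p-q)|\le Ce$.
\item $\xi_j(p_j-q_j)\ge c|\xi_j|-C$ for $j=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p'\in\overline\Pi$ be obtained from $p$ by replacing $p_j$ with $q_j+c\operatorname{sign}\xi_j$. The inequality $\sigma(p')\ge\sigma(p)+\xi\cdot(p'-p)$ gives the third claim, because $\sigma$ is bounded on $\overline\Pi$.

If $|p-q|\le c/2$, the first two claims follow from Taylor's formula and Lemma \ref{sigma}. Let $|p-q|>c/2$. Monotonicity of the subdifferential along the segment $[q,p]$ gives $e\ge C^{-1}$. By the third claim, $|\xi|\le C(e+1)$. Hence $X\le Ce$. Also $e\le CX$ and $X\ge c/2$. Both claims follow.
\end{proof}

\subsection{The variational principle}\label{sec:weak}

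A real function $h$ on a lattice domain is \emph{admissible} if $Dh\in\overline\Pi$ on all faces.

\begin{definition}
A function $U=u+ih$ is a \emph{weak solution} if $h$ is admissible and, on every face, the vector $\xi=(D_2u,-D_1u)$ belongs to $\partial\sigma(Dh)$.
\end{definition}

By Lemmas \ref{potential} and \ref{sigma}, the potentials of immersions are exactly the weak solutions with $Dh\in\Pi$ on all faces. By \eqref{stokes}, a weak solution satisfies
\begin{equation}\label{EL}
\sum_Q\xi\cdot D\psi=0\quad\text{for all $\psi$ that vanish on the boundary.}
\end{equation}

\begin{lemma}\label{variational}
The imaginary part $h$ of a weak solution minimizes $\sum_Q\sigma(Dh)$ among the admissible functions with the same boundary values. If $Dh^0\in\Pi$ on all faces, then there is a weak solution with $h=h^0$ on the boundary.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{EL} and the subgradient inequality.

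For the second, let $h$ be a minimizer with the boundary values of $h^0$. All the summands of the functional are continuous at $h^0$. So, by the sum and chain rules for subdifferentials \cite[Theorems 23.8, 23.9]{Roc}, there are $\xi\in\partial\sigma(Dh)$ satisfying \eqref{EL}. Take for $\psi$ the indicator of an interior vertex. We see that the increments $D_1u=-\xi_2$, $D_2u=\xi_1$ add up to zero around this vertex. The domain is simply connected, so $u$ exists.
\end{proof}

\section{Two regularity theorems}\label{sec:reg}

Denote by $\cB_r$ the set of faces whose centers lie in a square of half-side $r$ with sides parallel to the axes. Unless stated otherwise, the squares in a formula are concentric, and their center is taken as the origin.

For $r\ge10$, a \emph{cutoff for} $\cB_r$ is a function $0\le\eta\le1$ that equals $1$ on $\cB_r$, is supported in the interior of $\cB_{2r}$, and oscillates by $O(1/r)$ on each face. Writing $\eta_Q=|\eta|_Q$, one has
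\begin{equation}\label{leibniz}
D(\eta^2v)=\eta_Q^2\,Dv+O\big(r^{-1}\eta_Q|v|_Q\big),
\end{equation}
and the error term vanishes on $\cB_r$.

\subsection{The linear equation and a distortion estimate}

\begin{theorem}\label{linear}
Let $K$ be a compact subset of the open lower half-plane. There are $C,\gamma>0$ with the following property. Let $R\ge10$, and suppose that $D_2W=\kappa D_1W$ on $\cB_{4R}$, where $\kappa=\kappa(Q)\in K$. Then, for vertices $z,z'$ of the same parity in $\cB_R$,
$$
|W(z)-W(z')|\le Cm\Big(\frac{|z-z'|}{R}\Big)^\gamma,\qquad m^2=\frac1{R^{2}}\sum_{\cB_{4R}}|\Re W-a|_Q^2 .
$$
Here $a$ is any real function that depends only on the parity.
\end{theorem}

\begin{proof}
Write $W=v+iw$. The quantity $D_1w\,D_2v-D_2w\,D_1v=-\Im\kappa\,|D_1W|^2$ is comparable to $|DW|^2$. Apply \eqref{stokes} with $\phi=w$ and $\psi=\eta^2(v-a)$, where $\eta$ is a cutoff for $\cB_r$. By \eqref{leibniz} and the Cauchy--Schwarz inequality,
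$$
E(r):=\sum_{\cB_r}|DW|^2\le \frac C{r^{2}}\sum_{\cB_{2r}\setminus\cB_r}|v-a|_Q^2 .
$$
In particular, $E(2R)\le Cm^2$.

Now take squares centered anywhere in $\cB_R$. Let $a$ be the mean of $v$, on each parity class, over $\cB_{3r}\setminus\cB_{r/2}$. The Poincar\'e inequality on this annulus gives $E(r/2)\le C\big(E(3r)-E(r/2)\big)$, that is,
$$
E(r/2)\le\frac{C}{C+1}\,E(3r).
$$
Iterating, we get $E(r)\le Cm^2(r/R)^{2\gamma}$ for $1\le r\le R/2$. By the Poincar\'e inequality again, the means of $W$ over a parity class in two overlapping squares of size comparable to $r$ differ by at most $Cm(r/R)^\gamma$. Summing over dyadic values of $r$ proves the theorem.
\end{proof}

Theorem \ref{linear} applies to differences of potentials. Indeed, equation \eqref{eq} is invariant under all translations of $\Gamma$. If the angles of an immersion lie in $[\delta,\pi-\delta]$, then $D_1U$ lies in a compact convex subset of $S$. So, for $s\in\Gamma$, the function $W(z)=U(z+s)-U(z)$ satisfies $D_2W=\kappa D_1W$, where $\kappa$ is the mean of $g'$ over a segment in this subset.

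We need the following form of Reimann's theorem \cite{Rei}. \emph{If $f$ is a $k$-quasiconformal embedding of a square, then the mean square oscillation of the logarithm of its Jacobian, over the concentric square of half the size, is at most $C(k)$.} The theorem is usually stated for maps of the whole plane. The local form follows by writing $f$ as a quasiconformal map of the plane followed by a conformal map, and using the Koebe distortion theorem; see \cite{AIM} for these tools.

\begin{corollary}\label{koebe}
Let $f$ be an embedding of $\cB_{16R}$, $R\ge10$, with angles in $[\delta,\pi-\delta]$, and let $s=(1\pm i)/2$. For vertices $z,z'$ of the same parity in $\cB_R$, one has
$$
|\lambda(z,z+s)-\lambda(z',z'+s)|\le C\Big(\frac{|z-z'|}{R}\Big)^\gamma,
$$
where $C$ and $\gamma>0$ depend only on $\delta$.
\end{corollary}

\begin{proof}
The quadrilaterals belong to a compact family of shapes. So the piecewise linear extension of $f$ is $k(\delta)$-quasiconformal, and on each face the logarithm of its Jacobian differs by $O(1)$ from $2\Re\lambda$ of any side. We have $W(z)=U(z+s)-U(z)=-\chi(z)\lambda(z,z+s)$. By Reimann's theorem, $m\le C(\delta)$ for a suitable $a$. Apply Theorem \ref{linear}.
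\end{proof}

\subsection{Nearly affine height functions}

Call a real function $\ell$ \emph{biaffine} if it is affine on each parity class. Then $D\ell$ takes one value on each type of faces.

\begin{theorem}\label{flat}
For every $c>0$ there are $\delta_0,R_0,C>0$ with the following property. Let $u+ih$ be a weak solution on $\cB_R$ with $R\ge R_0$, and let $\ell$ be biaffine with $D\ell\in\Pi_c$. If $|h-\ell|\le\delta R$ on $\cB_R$ and $0<\delta\le\delta_0$, then
$$
|Dh-D\ell|\le C\sqrt\delta\quad\text{on every face of }\cB_{R/2}.
$$
\end{theorem}

In the proof, all constants depend only on $c$. For a biaffine $\ell$ with $D\ell\in\Pi_{c/4}$, put
$$
e_\ell=(\xi-\nabla\sigma(D\ell))\cdot D(h-\ell),\qquad \cE(r,\ell)=r^{-2}\sum_{\cB_r}e_\ell .
$$
The vector $\nabla\sigma(D\ell)$ is constant on each type of faces, so it can be subtracted from $\xi$ in \eqref{EL}:
\begin{equation}\label{EL2}
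\sum_Q(\xi-\nabla\sigma(D\ell))\cdot D\psi=0 .
\end{equation}
Take $\psi=\eta^2(h-\ell)$, where $\eta$ is a cutoff for $\cB_r$. By \eqref{leibniz} and Lemma \ref{convexity},
$$
\sum\eta_Q^2\,e_\ell\le \frac Cr\sum\eta_Q\,|h-\ell|_Q\,(\sqrt{e_\ell}+e_\ell).
$$
Absorbing the term with $\sqrt{e_\ell}$ into the left hand side, we obtain
\begin{equation}\label{cacc}
\cE(r,\ell)\le \frac{C}{r^{4}}\sum_{\cB_{2r}}|h-\ell|_Q^2+\frac Cr\,\max_{\cB_{2r}}|h-\ell|\cdot\cE(2r,\ell).
\end{equation}

The vectors $\xi$ can be arbitrarily large on nearly degenerate faces. The next lemma bounds them on average.

\begin{lemma}\label{start}
Under the assumptions of Theorem \ref{flat}, with $\delta_0$ small and $R_0$ large, one has $\cE(R/4,\ell)\le C\delta$.
\end{lemma}

\begin{proof}
Put
$$
k(z)=\ell(z)-2\delta R+16\delta\,(\|z\|_\infty-0.6R)_+,\qquad \psi=(h-k)_+ .
$$
Then $Dk\in\Pi_{c/2}$ for small $\delta$. Also $h>k$ on $\cB_{R/2}$, and $\psi=0$ for $\|z\|_\infty\ge0.8R$. On each face, $D_j\psi=t_j(D_jh-D_jk)$ with $t_j\in[0,1]$, and $t_j=1$ on $\cB_{R/2}$. By \eqref{EL} and the third claim of Lemma \ref{convexity},
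$$
0=\sum_{Q,j}t_j\,\xi_j\,(D_jh-D_jk)\ge\frac c2\sum_{\cB_{R/2}}|\xi|-CR^2 .
$$
Hence $\cE(R/2,\ell)\le C$. Now \eqref{cacc} with $r=R/4$ gives $\cE(R/4,\ell)\le C\delta^2+C\delta$.
\end{proof}

\begin{lemma}\label{decay}
There are $\tau\in(0,1/8)$ and $C_1,\nu_0,r_0>0$ with the following property. Suppose that $r\ge r_0$, $0<\nu\le\nu_0$, $D\ell\in\Pi_{c/2}$, and a weak solution on $\cB_r$ satisfies $\cE(r,\ell)\le\nu^2$. Then there is a biaffine $\ell'$ with
$$
|D\ell'-D\ell|\le C_1\nu,\qquad \cE(\tau r,\ell')\le\nu^2/4 .
$$
\end{lemma}

\begin{proof}
The constants $\tau$ and $C_1$ will be chosen below. If no $\nu_0,r_0$ work for them, there are counterexamples $h_n,\ell_n$ with $\nu_n\to0$ and $r_n\to\infty$. We may assume that the two values of $D\ell_n$ converge, and that $h_n-\ell_n$ has zero mean on each parity class.

On each parity class, interpolate the function
$$
v_n(z)=\frac{(h_n-\ell_n)(r_nz)}{\nu_nr_n}
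$$
bilinearly. Since $|D(h_n-\ell_n)|^2\le Ce_{\ell_n}$, both interpolations are bounded in the Sobolev space $W^{1,2}$ of the square $\|z\|_\infty<3/4$. Along a subsequence they converge, weakly in $W^{1,2}$ and strongly in $L^2$, to a pair $v=(v^+,v^-)$ of norm at most $C$.

In \eqref{EL2}, take $\psi(z)=r_n\varphi^{\pm}(z/r_n)$ on the two parity classes, with smooth, compactly supported $\varphi^\pm$. Divide by $\nu_nr_n^2$. By the second claim of Lemma \ref{convexity}, replacing $\xi-\nabla\sigma(D\ell_n)$ with $\nabla^2\sigma(D\ell_n)D(h_n-\ell_n)$ makes an error $O(\nu_n)$. Hence $v$ is a critical point of the functional
$$
\int q_+(v^+_x,v^-_y)+q_-(v^-_x,v^+_y),
$$
where $q_\pm$ are the Hessian forms of $\sigma$ at two points of $\Pi_{c/2}$. The integrand is a positive definite form in the four partial derivatives. So $v$ solves a strongly elliptic system with constant coefficients, and the interior estimates for such systems apply. If $T$ is the Taylor polynomial of $v$ of degree one at the origin, then
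$$
|\nabla T|\le C,\qquad |v-T|\le C\tau^2\quad\text{for }\|z\|_\infty\le3\tau .
$$

Put $\ell'_n(z)=\ell_n(z)+\nu_nr_nT(z/r_n)$. Then $|D\ell_n'-D\ell_n|\le C_1\nu_n$, which fixes $C_1$. Apply \eqref{cacc} to $\ell_n'$ with the radius $\tau r_n$. By the strong convergence, the first term is at most $C\nu_n^2(\tau^2+o(1))$.

Consider the second term. The first claim of Lemma \ref{convexity} implies $e_{\ell_n'}\le C(e_{\ell_n}+\nu_n^2)$, so $\cE(2\tau r_n,\ell_n')\le C\tau^{-2}\nu_n^2$. On each parity class, the functions $(h_n-\ell_n')(r_nz)/r_n$ are uniformly Lipschitz and tend to zero in $L^2$, hence uniformly. So the second term is $o(\nu_n^2)$.

If $\tau$ is chosen so that $C\tau^2<1/4$, we get $\cE(\tau r_n,\ell'_n)\le\nu_n^2/4$ for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
It suffices to prove the estimate for a face at the center of $\cB_R$, and then to apply it to squares of a smaller, comparable size centered at the faces of $\cB_{R/2}$. We may assume that $\tau r_0\ge1$ and $R_0\ge4r_0$.

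By Lemma \ref{start}, $\cE(R/4,\ell)\le\nu^2$ with $\nu=C\sqrt\delta$. Apply Lemma \ref{decay} repeatedly, halving $\nu$ each time, until the radius drops below $r_0$. The slopes move by at most $2C_1\nu$ in total, so they stay in $\Pi_{c/2}$ if $\delta_0$ is small. We end with a radius $r\in[1,r_0)$ and a biaffine $\ell^*$ such that $|D\ell^*-D\ell|\le2C_1\nu$ and $\cE(r,\ell^*)\le\nu^2$. On the central face, $|Dh-D\ell^*|^2\le Ce_{\ell^*}\le Cr_0^2\nu^2$.
\end{proof}

\section{Scaling limits}\label{sec:limits}

\subsection{Main Theorem 1}

Let $\Omega\subset\C$ be a bounded domain. A locally Lipschitz function $H$ on $\Omega$ is \emph{admissible} if $\nabla H\in\overline\Pi$ almost everywhere. It is a \emph{limit shape} if it minimizes
$$
I(H)=\int_\Omega\sigma(\nabla H)
$$
among the admissible functions $H'$ such that $H'-H$ tends to zero at $\partial\Omega$. By the theorem of Cohn, Kenyon and Propp \cite{CKP}, for domains with piecewise smooth boundary, $\frac4\pi H$ is the limit of the rescaled height functions of uniformly random domino tilings with the given boundary heights. Our proofs use only the minimizing property.

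The \emph{liquid region} $\cL$ is the largest open set on which $H$ is of class $C^1$ with $\nabla H\in\Pi$. There $H$ solves the elliptic equation $\operatorname{div}\nabla\sigma(\nabla H)=0$, and so it is smooth. The \emph{frozen set} is the set where $\nabla H\in\partial\Pi$. On $\cL$ we define $A\in S$ by $(\Im A,\Im g(A))=\nabla H$, and we put $\zeta=\tanh(A/2)$. By \eqref{zeta}, the right hand side of \eqref{belt} is $\zeta^2$.

We now work on the lattices $\eps\Gamma$. The symbol $D$ still denotes the plain differences along the diagonals, so the left hand sides of \eqref{diag} become $\eps^{-1}D_jf$. We say that $f_\eps\to f$ \emph{in $C^1$} on a set if $f_\eps\to f$ and $\eps^{-1}Df_\eps\to(f_x,f_y)$ uniformly on its compact subsets.

\begin{mainthm}\label{main1}
Let $H$ be a limit shape on $\Omega$, and let $\Omega_\eps\subset\Omega$ be lattice domains in $\eps\Gamma$ that contain any given compact subset of $\Omega$ for small $\eps$. Let $U_\eps=u_\eps+ih_\eps$ be weak solutions on $\Omega_\eps$, for example, potentials of immersions. Suppose that
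\begin{equation}\label{bdry}
\max|\eps h_\eps-H|\to0,
\end{equation}
where the maximum is taken over the boundary vertices of $\Omega_\eps$. Then the following holds.
\begin{enumerate}
\item $Dh_\eps\to\nabla H$ uniformly on compact subsets of $\cL$.
\item On the frozen set, $\dist(Dh_\eps,\partial\Pi)\to0$ in measure.
\item Let $U_\eps$ be the potentials of embeddings $f_\eps$, and let $\cL_0$ be a component of $\cL$. After composing the maps $f_\eps$ with similarities, every subsequence has a further subsequence that converges in $C^1$ on $\cL_0$. The limit $f$ is a diffeomorphism onto its image, and
$$
f_{\bar z}=\zeta^2f_z .
$$
In particular, $f$ is conformal if and only if $H$ is constant on $\cL_0$.
\end{enumerate}
\end{mainthm}

\begin{example}
For any limit shape $H$, Lemma \ref{variational} with $h^0=(1-\eps)H/\eps$ gives weak solutions that satisfy \eqref{bdry}. Let $H$ be the limit shape of the Aztec diamond, whose liquid region is the inscribed disk \cite{CEP}. For small $\eps$, these weak solutions are genuine discrete conformal immersions on any given smaller disk, and they degenerate outside the arctic circle.
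\end{example}

\subsection{Convergence of the slopes}

We prove the first two parts. Let $p_\eps$ be the step function equal to $Dh_\eps$ on the faces of $\Omega_\eps$ and to $\nabla H$ on the rest of $\Omega$. The area of this rest tends to zero. Let $Y$ be the set of points where $H$ is differentiable and $\nabla H\in\Pi$. Since $\sigma=0$ on $\partial\Pi$, we have $I(H)=\int_Y\sigma(\nabla H)$.

\begin{lemma}\label{upper}
One has $\limsup\int_\Omega\sigma(p_\eps)\le I(H)$.
\end{lemma}

\begin{proof}
For vertices of the same parity, let $d(z,z')$ be the least number of diagonals of faces of $\Omega_\eps$ in a path joining them. Put
$$
h^+(z)=\min_{z'}\Big(h_\eps(z')+\frac\pi2d(z,z')\Big),\qquad h^-(z)=\max_{z'}\Big(h_\eps(z')-\frac\pi2d(z,z')\Big),
$$
where $z'$ runs over the boundary vertices of the same parity as $z$. These functions are admissible and agree with $h_\eps$ on the boundary. The same is true of
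$$
\tilde h=\max\big(h^-,\min(h^+,H/\eps)\big).
$$

Fix $z_0\in Y$. There are $\rho,b>0$ such that $|H-H(z_0)|\le\frac\pi2\rho-b$ on the $\ell^1$-circle of radius $\rho$ about $z_0$. Let $z$ be a vertex of a face containing $z_0$. Every path from $z$ to a boundary vertex $z'$ crosses this circle, so
$$
|H(z)-H(z')|\le\frac\pi2\,\eps\, d(z,z')-b+O(\eps).
$$
By \eqref{bdry}, $h^-(z)<H(z)/\eps<h^+(z)$ for small $\eps$. Hence $D\tilde h\to\nabla H(z_0)$ on that face.

Since $\sigma$ is bounded and nonpositive on $\overline\Pi$, it follows that
$$
\limsup\int_{\Omega_\eps}\sigma(D\tilde h)\le\int_Y\sigma(\nabla H)=I(H).
$$
By Lemma \ref{variational}, the integral for $h_\eps$ does not exceed the one for $\tilde h$.
\end{proof}

On each parity class, the functions $\eps h_\eps$ are locally uniformly Lipschitz. A shortest lattice path from a vertex $z$ to the boundary of $\Omega_\eps$, together with \eqref{bdry}, shows that
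$$
|\eps h_\eps(z)-H(z)|\le C\dist(z,\partial\Omega)+o(1).
$$
It is enough to prove the theorem for a subsequence of any given sequence. So we may assume that $\eps h_\eps$ converges on the two parity classes, locally uniformly, to admissible functions $H^+$ and $H^-$, and that $H^\pm-H$ tend to zero at $\partial\Omega$. Each type of faces occupies half of the area, hence $p_\eps$ converges weakly in $L^2(\Omega)$ to $\nabla\bar H$, where $\bar H=(H^++H^-)/2$.

By the lower semicontinuity of convex integrals and the minimality of $H$,
$$
\liminf\int\sigma(p_\eps)\ge I(\bar H)\ge I(H),
$$
$$
\liminf\int\sigma\Big(\frac{p_\eps+\nabla H}2\Big)\ge I\Big(\frac{\bar H+H}2\Big)\ge I(H).
$$
Together with Lemma \ref{upper}, this gives $\int\sigma(p_\eps)\to I(H)$ and
$$
\int_\Omega\Big[\frac{\sigma(p_\eps)+\sigma(\nabla H)}2-\sigma\Big(\frac{p_\eps+\nabla H}2\Big)\Big]\to0 .
$$
The integrand is nonnegative. At a point $z\in Y$, the half of the segment $[\nabla H,p_\eps]$ adjacent to $\nabla H$ lies in a compact subset of $\Pi$ independent of $\eps$. So the integrand is at least $b(z)|p_\eps-\nabla H|^2$ with $b(z)>0$. Therefore $p_\eps\to\nabla H$ in measure on $Y$.

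It follows that $\int_Y\sigma(p_\eps)\to I(H)$, and hence $\int_{\Omega\setminus Y}\sigma(p_\eps)\to0$. Since $\sigma<0$ on $\Pi$, this proves the second part.

It also follows that $\nabla H^+=\nabla H^-=\nabla H$ on $\cL$. Fix $z_0\in\cL$ and a small $\delta>0$. On a small enough square of half-side $\rho$ about $z_0$, each of the functions $H^\pm$ is within $\delta\rho/2$ of an affine function with gradient $\nabla H(z_0)$. So, for small $\eps$, Theorem \ref{flat} applies with $R=\rho/\eps$. It gives $|Dh_\eps-\nabla H(z_0)|\le C\sqrt\delta$ on the square of half the size. Since $\nabla H$ is continuous on $\cL$, this proves the first part.

\subsection{Convergence of the maps}

We prove the third part. By the first part, $D_1U_\eps\to A$ and $D_2U_\eps\to g(A)$ uniformly on compact subsets of $\cL_0$. In particular, on such subsets the angles stay bounded away from $0$ and $\pi$.

Let $s=\eps(1+i)/2$. Every face has exactly one side $[z,z+s]$ with $z$ even. By \eqref{lam}, for both types of faces,
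$$
V_\eps=\lambda(z,z+s)+\tfrac12(D_1U_\eps+D_2U_\eps).
$$
Apply Corollary \ref{koebe} with $R$ comparable to $1/\eps$. It shows that the first summand is H\"older continuous on compact subsets of $\cL_0$, uniformly in $\eps$.

Composing with a similarity adds a constant to $V_\eps$ and does not change $DU_\eps$. So we may assume that $V_\eps$ vanishes on a face containing a fixed point of $\cL_0$, and that $f_\eps$ vanishes at one of its vertices. By the Arzel\`a--Ascoli theorem, along a subsequence $V_\eps$ converges locally uniformly to a continuous function $V$. The images of the edges have length $O(\eps)$, and by \eqref{diag} the maps converge in $C^1$ to a map $f$ with
\begin{equation}\label{df}
f_x=e^V\sqrt{\cosh A},\qquad f_y=\frac{i\,e^V}{\sqrt{\cosh A}} .
\end{equation}
Therefore $f_z\ne0$ and
$$
\frac{f_{\bar z}}{f_z}=\frac{\cosh A-1}{\cosh A+1}=\zeta^2 .
$$
Since $|\zeta|<1$, the map $f$ is an orientation preserving local diffeomorphism. If two points had the same image, then, by the stability of the local degree, so would two nearby points under $f_\eps$ for small $\eps$. Hence $f$ is injective. Finally, $\zeta=0$ if and only if $\nabla H=0$. This completes the proof of Main Theorem \ref{main1}. \qed

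\subsection{Maps onto convex polygons}

Let $z_0,z_1,\ldots$ now denote the consecutive boundary vertices of $\Omega_\eps$, in the counterclockwise order. Let $\vartheta_j$ be the direction of the edge $z_jz_{j+1}$, chosen so that $|\vartheta_0|\le\pi$ and $\vartheta_j-\vartheta_{j-1}\in\{0,\pm\pi/2\}$. Put
$$
t_\eps(z_m)=\frac2\pi\sum_{j=1}^m\chi(z_j)(\vartheta_j-\vartheta_{j-1}).
$$
This is a familiar function. Domino tilings correspond to perfect matchings of the graph of $\Omega_\eps$, and Thurston's boundary height \cite{Thu} is, up to the choice of sign, the sum of the numbers of missing edges at the vertices $z_j$, taken with the signs $\chi(z_j)$. At $z_j$ there are $1+\frac2\pi(\vartheta_j-\vartheta_{j-1})$ missing edges. So $t_\eps$ differs from Thurston's height by a bounded amount.

\begin{corollary}\label{convex}
Let $H$ and $\Omega_\eps$ be as in Main Theorem \ref{main1}. Suppose that $\eps\max_j|\vartheta_j|\to0$ and that $\frac\pi4\eps t_\eps-H$ tends to zero uniformly on the boundary vertices, up to additive constants. Then the conclusions of Main Theorem \ref{main1} hold for every sequence of embeddings of $\Omega_\eps$ onto convex polygons. In particular, if $\eps\max|t_\eps|\to0$, then all their normalized limits are conformal embeddings of $\Omega$.
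\end{corollary}

\begin{proof}
Put $\vartheta'_j=\vartheta_j+\Im\lambda(z_jz_{j+1})$, with the branch of the logarithm for which $|\vartheta_0'|\le\pi$. The differences $\vartheta'_j-\vartheta_{j-1}'$ are the exterior angles of the image. By convexity, the sequence $\vartheta'_j$ is monotone and bounded by $3\pi$, so its alternating sums are bounded. Hence
\begin{align*}
h_\eps(z_m)-h_\eps(z_0)&=\sum_{j<m}\chi(z_j)(\vartheta_j-\vartheta'_j)\\
&=\frac\pi4\,t_\eps(z_m)+O\big(1+\max_j|\vartheta_j|\big).
\end{align*}
This gives \eqref{bdry} after adding a constant to $h_\eps$. The function $H=0$ is a limit shape with $\cL=\Omega$, because $\sigma$ is convex and even and so has its minimum at the origin. The last claim follows.
\end{proof}

For a rectangle bounded by four lattice lines, $t_\eps$ is bounded, and the limits are conformal.

\section{Every solution of the Beltrami equation is a limit}\label{sec:converse}

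\subsection{Main Theorem 2}

\begin{mainthm}\label{main2}
Let $\Omega$ be a simply connected domain, and let $H$ be a smooth solution of $\operatorname{div}\nabla\sigma(\nabla H)=0$ on $\Omega$ with $\nabla H\in\Pi$. Let $f$ be a smooth diffeomorphism of $\Omega$ onto a plane domain that satisfies \eqref{belt}. Then, for every compact set $K\subset\Omega$ and all small $\eps$, there are discrete conformal embeddings $f_\eps$ of lattice domains containing $K$ such that $f_\eps\to f$ in $C^1$ and $\eps h_\eps\to H$ uniformly on $K$.
\end{mainthm}

We first rewrite the equations. By Lemma \ref{sigma}, the equation for $H$ and the identity $H_{xy}=H_{yx}$ are the real and imaginary parts of
\begin{equation}\label{burgers}
A_y=g'(A)A_x .
\end{equation}
This is the complex Burgers equation of \cite{KO}. It says that there is a function $\mathcal U$ with $\mathcal U_x=A$, $\mathcal U_y=g(A)$ and $\Im\mathcal U=H$.

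Since $g'=-i/\cosh A$, equation \eqref{burgers} also implies that the form
$$
\omega=\sqrt{\cosh A}\;dx+\frac{i\,dy}{\sqrt{\cosh A}}
$$
is closed. Its primitive $F$ solves the complex eikonal equation $F_xF_y=i$, and the solutions of \eqref{belt} are, locally, the holomorphic functions of $F$. In particular, $df=e^V\omega$ with a smooth function $V$, as in \eqref{df}. From $d\omega=0$ and $d(df)=0$ we get
\begin{equation}\label{Veq}
V_y=-g'(A)V_x .
\end{equation}

\subsection{Proof of Main Theorem 2}

Choose a Jordan domain $\Omega'$ with $K\subset\Omega'$ and $\overline{\Omega'}\subset\Omega$. Choose lattice domains $\Omega'_\eps\subset\Omega'$ that exhaust it, and on their vertices put
$$
U^0=u^0+ih^0=\eps^{-1}\mathcal U+\tfrac12\chi V .
$$
On a face whose horizontal diagonal has parity $\chi$, with all functions evaluated at the center of the face,
$$
D_1U^0=A+\tfrac12\chi\eps V_x+O(\eps^2),\qquad D_2U^0=g(A)-\tfrac12\chi\eps V_y+O(\eps^2).
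$$
By \eqref{Veq}, $D_2U^0=g(D_1U^0)+O(\eps^2)$. So $Dh^0\in\Pi_c$ for some $c>0$ and all small $\eps$, and the vector $\xi^0=(D_2u^0,-D_1u^0)$ equals $\nabla\sigma(Dh^0)+O(\eps^2)$.

By Lemma \ref{variational}, there is a weak solution $U=u+ih$ with $h=h^0$ on the boundary. Put $e=(\xi-\nabla\sigma(Dh^0))\cdot D(h-h^0)$. By \eqref{stokes}, $\sum(\xi-\xi^0)\cdot D(h-h^0)=0$. There are $O(\eps^{-2})$ faces, so Lemma \ref{convexity} gives
$$
\sum e\le C\eps^2\sum|D(h-h^0)|\le C\eps\Big(\sum e\Big)^{1/2}.
$$
Thus $\sum e\le C\eps^2$. By Lemma \ref{convexity} again,
\begin{equation}\label{close}
\sum_Q|D(U-U^0)|^2\le C\eps^2 .
\end{equation}
In particular, $Dh\in\Pi$ on all faces, and $U$ is the potential of an immersion $f_\eps$.

Add constants to $U$ on the two parity classes so that $U=U^0$ at the two ends of an edge near a fixed point of $K$. In a compact subset of $\Omega'$, every vertex is joined to one of these two by a path of $O(1/\eps)$ diagonals. By \eqref{close} and the Cauchy--Schwarz inequality, $U-U^0=O(\sqrt\eps)$ there. Hence $\eps h\to H$, $D_1U\to A$, and the mean of $\lambda$ over a face tends to $V$. By \eqref{diag}, after a translation, $f_\eps\to f$ in $C^1$ on $\Omega'$.

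It remains to check injectivity. Take a Jordan curve $\gamma\subset\Omega'$ that surrounds a compact neighborhood $K'$ of $K$, and take lattice domains between $K$ and $K'$, enlarging $K'$ if necessary. The piecewise linear extension of $f_\eps$ is an orientation preserving local homeomorphism. So the number of preimages of a point inside $\gamma$ equals the winding number of $f_\eps(\gamma)$ about this point. For small $\eps$ and points of $f_\eps(K')$, this is the same as for $f(\gamma)$, namely, one. Hence $f_\eps$ is injective on $K'$. \qed

\section{Maps of the whole lattice}\label{sec:entire}

\begin{mainthm}\label{main3}
Let $f$ be a discrete conformal immersion of the whole lattice $\Gamma$.
\begin{enumerate}
\item If the angles are bounded away from $0$ and $\pi$, then the potential is affine on each parity class. Consequently, the translations by $\Z[i]$ act on the image by similarities.
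\item If, in addition, $f$ is an embedding, then it is a half-turn tiling.
\item If $h(z)=p\cdot z+o(|z|)$ with $p\in\Pi$, then $f$ is a half-turn tiling, with no assumption on the angles or on injectivity. If $p=0$, it is a square grid.
\end{enumerate}
\end{mainthm}

\begin{proof}
We start with a remark. Suppose that $DU$ is the same on all faces. Then $U$ is a real-linear function $L$ plus a function of the parity, and $\lambda(zz')=L(z-z')+\mathrm{const}$ for even $z$ and odd $z'$. The half-turn of $\Gamma$ about the midpoint of an edge swaps the parities and reverses vectors, so it preserves $\lambda$. Hence it corresponds to a half-turn of the image, and $f$ is a half-turn tiling.

For the first part, take $W(z)=U(z+s)-U(z)$ with $s=1$ or $s=i$. The values of $W$ are values of $D_1U$ or $D_2U$, so $W$ is bounded. Letting $R\to\infty$ in Theorem \ref{linear}, we see that $W$ is constant on each parity class. So $U$ is affine on each class, and a translation by an element of $\Z[i]$ adds a constant to $\lambda$.

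For the second part, let $R\to\infty$ in Corollary \ref{koebe}. For both $s=(1\pm i)/2$, the function $U(z+s)-U(z)$ is constant on each parity class. Hence $DU(Q+s)=DU(Q)$ for all faces $Q$, and $DU$ is constant.

For the third part, apply Theorem \ref{flat} with $\ell(z)=p\cdot z$ and $R\to\infty$. We can let $\delta\to0$, so $Dh=p$ on all faces. By \eqref{zeta}, $DU$ is constant, and it vanishes if $p=0$.
\end{proof}

The first part applies, in particular, to the orbits of the cross-ratio dynamics. Suppose that the full orbit of a closed polygon under the relation with $\alpha=1/2$ is an immersion with angles bounded away from $0$ and $\pi$. Then each of its polygons is carried to itself by a similarity that shifts the vertices by two.

\end{document}
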